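\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bc}{\mathbf c}

\begin{document}
\title[Groups quasi-isometric to solvable groups]{Groups quasi-isometric to solvable groups are virtually indicable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shalom showed that a group quasi-isometric to an infinite amenable group with property $H_{FD}$, for instance a polycyclic group, has a finite-index subgroup that maps onto $\Z$. Many solvable groups lack this property. We prove that the conclusion nevertheless holds for every group quasi-isometric to an infinite finitely generated solvable group. In particular, no infinite torsion group and no infinite simple group is quasi-isometric to a solvable group. The proof is an induction along the derived series. It loosely resembles the thickening and slicing induction by which Bensaid proved that rank is monotone under coarse embeddings.
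\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper establishes an algebraic property shared by all groups that are quasi-isometric to an infinite solvable group. We first review what is known about such groups.

\subsection{Quasi-isometries of solvable groups}
A map $f:G\to H$ between finitely generated groups is a \emph{quasi-isometry} if its image is coarsely dense and, for some $L\ge1$, the word metrics satisfy
$$L^{-1}d(g,g')-L\le d(f(g),f(g'))\le L\,d(g,g')+L .$$
By Gromov's theorem \cite{Gr1}, a group quasi-isometric to a nilpotent group is virtually nilpotent. Dyubina \cite{Dy} showed that the corresponding statement for solvable groups is false, already for $\Z\wr\Z$. The problem of deciding which algebraic features of solvable groups do survive is surveyed by Farb and Mosher \cite{FM1}.

Precise answers are known for particular families. These include finitely presented non-polycyclic abelian-by-cyclic groups \cite{FM2}, lattices in $\mathrm{Sol}$ and lamplighters over $\Z$ \cite{EFW}, many abelian-by-abelian polycyclic groups \cite{Pe}, and lamplighters over finitely presented one-ended groups \cite{GT}. A recent preprint \cite{OAI} proves that a group quasi-isometric to a polycyclic group is virtually polycyclic. Each of these results relies on a geometric model of the groups concerned, and a general solvable group has no such model.

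A method that needs no model was introduced by Shalom \cite{Sh}. Call a group \emph{virtually indicable} if some finite-index subgroup maps onto $\Z$. Every infinite finitely generated solvable group is virtually indicable. A group has \emph{property $H_{FD}$} if each of its unitary representations with nonzero reduced first cohomology has a nonzero finite-dimensional subrepresentation. Shalom proved that $H_{FD}$ is a quasi-isometry invariant among amenable groups, and that it makes an infinite amenable group virtually indicable. The property holds for polycyclic groups and for lamplighters over $\Z$ \cite{Sh}, for solvable groups of finite Pr\"ufer rank \cite{CT}, and under conditions on random walks or F\o lner sets \cite{EO,EZ}. It fails for $\Z\wr\Z$ \cite{Sh}, for $(\Z/2\Z)\wr\Z^3$, and for every wreath product of two infinite amenable groups \cite{BZ}. So this method cannot cover all solvable groups.

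\subsection{Main results}
Shalom's work leaves the following question open.

\begin{question}
Is every finitely generated group quasi-isometric to an infinite solvable group virtually indicable?
\end{question}

We answer it with no assumption on rank, derived length, linearity or presentation.

\begin{thm}[see Theorem \ref{general}]\label{main}
Let $G$ be an infinite finitely generated solvable group. Every finitely generated group quasi-isometric to $G$ has a finite-index subgroup that maps onto $\Z$.
\end{thm}

\begin{cor}
An infinite finitely generated group that is torsion or simple is not quasi-isometric to any finitely generated solvable group.
\end{cor}
\begin{proof}
A torsion group has no subgroup mapping onto $\Z$. An infinite simple group is perfect and has no proper subgroup of finite index.
\end{proof}

\begin{rem}
One cannot replace ``solvable'' by ``amenable and virtually indicable'', as the construction of \cite{Dy} shows. Let $T$ be an infinite finitely generated amenable torsion group. The groups $\Z\wr T$ and $D_\infty\wr T$ have isomorphic Cayley graphs, and the first maps onto $\Z$. Let $L$ be a normal subgroup of finite index in the second. The commutator of a reflection at a given site with a nontrivial element of $L\cap T$ lies in $L$ and inverts the translations at that site. So any homomorphism $L\to\Z$ kills the translations contained in $L$. Every element of $L$ has a power that is a product of these, so the homomorphism is zero.
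\end{rem}

The proof uses only one direction of each quasi-isometry at a time. In Section \ref{coverings} we define \emph{coverings}, which are stationary random analogues of surjective homomorphisms. In these terms the result takes a more general form.

\begin{thm}\label{general}
Let $G_0,\dots,G_\ell$ be infinite finitely generated solvable groups, with $G_0$ of derived length $\ell$. Let $\Gamma_1,\dots,\Gamma_\ell$ be finitely generated amenable groups. If there are coverings
$$G_0\to\Gamma_1\to G_1\to\Gamma_2\to\dots\to\Gamma_\ell\to G_\ell,$$
then at least one of the $\Gamma_i$ is virtually indicable.
\end{thm}

\subsection{Idea of the proof}
The argument loosely resembles Bensaid's proof that rank is monotone under coarse embeddings \cite{Be}. That proof climbs through the factors of a product. A cycle whose image is hard to fill is thickened along the next, commuting, factor, and a filling is sliced by the co-area formula. The outcome is an alternative: either the thickened cycle is again hard to fill, or the new factor is compressed. We run an alternative of this kind along the derived series. Reduced cohomology classes replace cycles that are hard to fill, energy replaces mass, and we slice along the heat flow instead of a distance function. No theorem of \cite{Be} is used.

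Let $A$ be a term of the derived series of $G$, which we call a \emph{layer}. Run a random walk in a representation of $G$, and then resample its steps that lie in $A$. The layer is compressed if this leaves some vector correlated with its former position. Otherwise we call the representation \emph{$A$-noisy}. The argument has three parts.

\begin{itemize}
\item \emph{Thickening.} A harmonic cocycle that vanishes on $[A,A]$ sends commutator rectangles in $A$ to closed paths. We deduce that it is zero unless $A$ is compressed (Theorem \ref{thicken}).
\item \emph{Slicing.} Let $G\to H$ be a covering. Suppose that some vectors are almost unaffected by resampling, and remain visible from $H$ after a long run of the heat flow. We write the visible part as a sum over time. Some slices then converge to a harmonic cocycle that vanishes on $A$ and is visible from $H$ (Theorem \ref{slice}).
\item \emph{Solvability of the target.} If $H$ is solvable, such vectors can be built from any weakly mixing representation of $H$ in which $A$ is compressed (Theorem \ref{target}).
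\end{itemize}

If $\Gamma$ is amenable and not virtually indicable, all its reduced first cohomology lies in weakly mixing representations. The three parts then show that each passage through $\Gamma$ pushes the pulled-back cohomology one layer deeper. After $\ell$ passages nothing is left. This is absurd, since pulling back is injective.

Several tools are taken from elsewhere. Pulling back and transferring cocycles along a coupling is Shalom's method \cite{Sh}, and the coupling is Gromov's \cite{Gr2}. Harmonic cocycles go back to Guichardet \cite{Gu}, and their construction by rescaled limits to Mok \cite{Mo} and Korevaar--Schoen \cite{KS}. Relative squares come from the structure theory of Furstenberg \cite{Fu} and Zimmer \cite{Zi}. Resampling is the device of noise sensitivity \cite{BKS}. The closest precedent we know for Theorem \ref{thicken} is the coupling argument of \cite[Section 3]{BZ}.

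\subsection{Organization of the paper}
Section 2 sets up coverings and resampling. Sections 3 and 4 contain the thickening and the slicing. Section 5 treats solvable targets and proves Theorems \ref{general} and \ref{main}. Section 6 lists some questions.

\section{Background}
The groups $G,H,\Gamma$ are finitely generated, with word length $|\cdot|$. Representations are unitary, on separable complex Hilbert spaces. We write $v\in\pi$ for a vector of the representation $\pi$, and often $gv$ for $\pi(g)v$.

\subsection{Cocycles}
A \emph{cocycle} of $\pi$ is a map $b$ from $G$ to its Hilbert space with $b(gg')=b(g)+g\,b(g')$. The \emph{coboundary} of $v$ is $dv(g)=gv-v$. An \emph{almost coboundary} is a pointwise limit of coboundaries.

A representation is \emph{weakly mixing} if it has no nonzero finite-dimensional subrepresentation. Equivalently, the representation $\pi\otimes\bar\pi$ on Hilbert--Schmidt operators has no nonzero invariant vector. Every representation is the sum of a weakly mixing one and of finite-dimensional ones.

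\begin{lem}\label{finite}
\begin{enumerate}
\item If $\Gamma$ is amenable and not virtually indicable, every cocycle of a sum of finite-dimensional representations of $\Gamma$ is an almost coboundary.
\item An infinite solvable group $H$ has a cocycle that is not an almost coboundary.
\end{enumerate}
\end{lem}
\begin{proof}
(1) It suffices to treat one finite-dimensional summand. The cocycle defines an affine isometric action, whose image is a finitely generated amenable linear group. By the Tits alternative \cite{Ti} this image is virtually solvable. It is not virtually indicable, so it is finite and fixes a point.

(2) Induce a homomorphism onto $\Z$ from a finite-index subgroup. This gives an unbounded cocycle in finite dimension, where the space of coboundaries is closed.
\end{proof}

\subsection{Coverings}\label{coverings}
\begin{defn}
A \emph{covering} $\bc:G\to H$ consists of a measure-preserving action of $G$ on a standard probability space $(\Omega,m)$, a measurable subset $\Omega_0\subset\Omega$, and a measurable map $c:G\times\Omega\to H$, such that:
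\begin{enumerate}
\item $c(gg',x)=c(g,g'x)\,c(g',x)$, and each $c(g,\cdot)$ has finite range;
\item finitely many translates of $\Omega_0$ cover $\Omega$;
\item for each $h\in H$ there is a measurable map $g_h:\Omega_0\to G$ with finite range, such that $c(g_h(x),x)=h$ and $T_hx:=g_h(x)x$ defines a bijection of $\Omega_0$.
\end{enumerate}
\end{defn}

A surjective homomorphism is a covering in which $\Omega$ is a point. Given a second covering $\bc':H\to H'$, the \emph{composite} is defined on $\Omega\times\Omega'$. Its action is $g(x,x')=(gx,c(g,x)x')$, its cocycle is $c'(c(g,x),x')$, and its subset is $\Omega_0\times\Omega_0'$. For (3), an element $k\in H'$ is lifted at $(x,x')$ to $g_h(x)$, where $h=g'_k(x')$. For (2), move $x$ into $\Omega_0$, and then use the lifts $g_h$ to move $x'$ into $\Omega_0'$.

\begin{lem}\label{exist}
If $G$ is amenable and quasi-isometric to $H$, there is a covering $G\times\Z/n\Z\to H$ for some $n\ge1$.
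\end{lem}
\begin{proof}
Let $f_0:G\to H$ be a quasi-isometry, and let $h_1,\dots,h_n$ enumerate a large ball of $H$. Then $(g,i)\mapsto f_0(g)h_i$ is a surjective quasi-isometry. After renaming $G\times\Z/n\Z$ as $G$, we may thus assume that $f_0$ is onto.

For $L$ large, let $\Omega$ be the set of pairs $(f,D)$ such that $f:G\to H$ is a quasi-isometry with constant $L$, $f(1)=1$, $D\subset G$, and $f|_D$ is a bijection onto $H$. This set is nonempty, and compact for pointwise convergence. Put
$$g(f,D)=\big(f(g^{-1})^{-1}f(g^{-1}\,\cdot\,),\,gD\big),\qquad c(g,(f,D))=f(g^{-1})^{-1}.$$
This is a continuous action, so amenability gives an invariant probability measure $m$. Condition (1) is immediate.

Let $\Omega_0=\{1\in D\}$. The element of $D$ that $f$ sends to $1$ has bounded length, which gives (2). For (3), let $g_h(f,D)$ be the inverse of the element of $D$ that $f$ sends to $h^{-1}$. Then $T_h$ maps $\Omega_0$ to itself and has inverse $T_{h^{-1}}$.
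\end{proof}

\subsection{Pull-back and transfer}
Let $\bc:G\to H$ be a covering and let $\rho$ be a representation of $H$ on $\cH$. The \emph{pull-back} $\bc^*\rho$ is the representation of $G$ on $L^2(\Omega;\cH)$ given by
$$(gF)(gx)=\rho(c(g,x))F(x).$$
A cocycle $b$ of $\rho$ pulls back to the cocycle $\bc^*b(g)(gx)=b(c(g,x))$. If $\iota\xi$ is the constant function with value $\xi\in\cH$, then $\bc^*d\xi=d\,\iota\xi$. Pull-backs respect direct sums and composition of coverings.

Let $\mathcal I$ be the $\sigma$-algebra of $G$-invariant sets. By (2), $\E[1_{\Omega_0}|\mathcal I]$ is bounded away from zero. The function
$$w=1_{\Omega_0}/\E[1_{\Omega_0}|\mathcal I]$$
is therefore bounded, and $\E[w|\mathcal I]=1$. Each $T_h$ is a bijection made of finitely many translations, so it preserves $w\,dm$. Define the \emph{transfer} $\tau:\bc^*\rho\to\rho$ by $\tau F=\int wF\,dm$.

\begin{lem}\label{transfer}
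\begin{enumerate}
\item For each $h\in H$ there is a finite set $E_h\subset G$, independent of $\rho$, such that $\|h\,\tau F-\tau F\|\le\|w\|_\infty\sum_{g\in E_h}\|gF-F\|$.
\item $\bc^*b$ is an almost coboundary if and only if $b$ is.
\item If $\rho$ is weakly mixing, then so is $\bc^*\rho$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $E_h$ be the range of $g_h$. For a cocycle $\beta$ of $\bc^*\rho$, put
$$\tau_h\beta=\int_{\Omega_0}w(x)\,\beta(g_h(x))(T_hx)\,dm(x).$$
Then $\|\tau_h\beta\|\le\|w\|_\infty\sum_{g\in E_h}\|\beta(g)\|$. Moreover $\tau_h(dF)=h\,\tau F-\tau F$ and $\tau_h(\bc^*b)=b(h)$. This proves (1) and one direction of (2). The other direction holds because each $c(g,\cdot)$ has finite range.

For (3), suppose that $F_1,\dots,F_d$ is an orthonormal basis of an invariant subspace of $\bc^*\rho$. Then $T(x)=(\sum_kF_k(x)F_k(x)^*)^{1/2}$ is a nonzero invariant vector of $\bc^*(\rho\otimes\bar\rho)$, and its values are positive operators. The set $\{T\ne0\}$ is invariant, so it meets $\Omega_0$ in positive measure. Hence $\tau T\neq0$, and $\tau T$ is invariant by (1).
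\end{proof}

\subsection{Hilbert bundles}
Let $H$ act on a standard probability space $(Z,\nu)$, preserving the class of $\nu$. A \emph{bundle over $Z$} is a representation on a direct integral $\int^\oplus\cH_z\,d\nu(z)$ of the form
$$(h\xi)(hz)=J(h,z)^{1/2}\,U(h,z)\,\xi(z),$$
where $U(h,z):\cH_z\to\cH_{hz}$ is unitary and $J$ is the Radon--Nikodym factor. Its \emph{relative square} is the bundle whose fibres are the Hilbert--Schmidt operators on $\cH_z$, with $U$ acting by conjugation. We call a bundle \emph{finite} if $\nu$ is invariant and the fibres have bounded dimension. We write $|\cdot|$ for norms in the fibres.

\begin{lem}\label{bundle}
A bundle over $Z$ is a direct sum of invariant sub-bundles. One of them has a weakly mixing relative square. The others are finite bundles of constant rank, over invariant probability measures on $Z$.
\end{lem}
\begin{proof}
Suppose that the relative square has an invariant subspace with orthonormal basis $T_1,\dots,T_d$. Then $T=(\sum_kT_kT_k^*)^{1/2}$, computed fibrewise, is a nonzero invariant vector. So $|T|^2d\nu$ is a finite invariant measure, and the top eigenspaces of the nonzero $T(z)$ form an invariant sub-bundle of finite rank. Split this sub-bundle according to its rank, pass to the orthogonal complement, and conclude by exhaustion.
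\end{proof}

\subsection{Random walks and resampling}
From now on $G$ is solvable of derived length $\ell$, with derived series $G=G^{(0)}>\dots>G^{(\ell)}=1$. For $0\le i<\ell$, fix a symmetric probability measure $\mu_i$ whose support is exactly $G^{(i)}$, with $\mu_i(1)\ge\frac12$ and $\sum_g|g|^2\mu_i(g)<\infty$. Put $\mu=\frac1\ell\sum_i\mu_i$.

In a representation $\pi$ of $G$, let $P=\sum_g\mu(g)\pi(g)$ and $\Delta=1-P$. Then $0\le P\le1$, and $P^t$ converges strongly to the projection onto the invariant vectors. The formula
$$\langle b,b'\rangle=\sum_g\mu(g)\langle b(g),b'(g)\rangle$$
makes the space of cocycles a Hilbert space, with the topology of pointwise convergence. A cocycle $\beta$ is \emph{harmonic} if $\sum_g\mu(g)\beta(g)=0$. The harmonic cocycles form the orthogonal complement of the almost coboundaries. The \emph{energy} is
$$\cE(v,v')=\langle\Delta v,v'\rangle=\tfrac12\langle dv,dv'\rangle,\qquad\cE(v)=\cE(v,v).$$

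Fix a layer $A=G^{(i)}$ with $i<\ell$. Let $(I_j,s_j)_{j\ge1}$ be independent pairs, where $I_j$ is uniform in $\{0,\dots,\ell-1\}$ and $s_j$ has conditional law $\mu_{I_j}$. Let $\cF$ be the $\sigma$-algebra generated by all the $I_j$ and by those $s_j$ with $I_j\ne i$. Put $X_n=s_1\cdots s_n$. Let $X_n'$ be obtained from $X_n$ by resampling independently the steps with $I_j=i$. Since $A$ is normal, $X_n$ and $X_n'$ lie in the same coset of $A$.

The operators $R_j=\E[\pi(s_j)|\cF]$ are independent, identically distributed contractions with mean $P$. Put $W_n=R_1\cdots R_n=\E[\pi(X_n)|\cF]$. The quantity
$$\E\|W_nv\|^2=\E\langle X_nv,X_n'v\rangle$$
is non-increasing in $n$. Define
$$\cS(v)=\lim_n\E\|W_nv\|^2,\qquad \cN(v)=\|v\|^2-\cS(v)=\lim_n\tfrac12\,\E\|X_nv-X'_nv\|^2 .$$
Both are bounded non-negative quadratic forms, additive over direct sums of representations.

\begin{defn}
We call $\cN(v)$ the \emph{noise} of $v$. The representation $\pi$ is \emph{$A$-noisy} if $\cS=0$, that is, if $\cN(v)=\|v\|^2$ for all $v\in\pi$.
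\end{defn}

Finally, put
$$\cE_A(v)=\|v\|^2-\Big\|\sum_a\mu_i(a)av\Big\|^2=\tfrac12\sum_{a,a'}\mu_i(a)\mu_i(a')\|av-a'v\|^2 .$$

\begin{lem}\label{noise}
For every $v\in\pi$:
\begin{enumerate}
\item $\E\,\cN(W_nv)\to0$;
\item $\E\,\cN(X_nv)\le\cN(v)$ for all $n$;
\item $\sum_{j\ge0}\cE_A(P^jv)\le\ell\,\cN(v)$.
\end{enumerate}
\end{lem}
\begin{proof}
By independence, $\E\,\cS(W_nv)=\cS(v)$. This gives (1). By convexity $\E\,\cS(X_nv)\ge\E\,\cS(W_nv)$, which gives (2). Taking $n=1$ and using the convexity of $\cN$, we get
$$\cN(v)=\E\big(\|v\|^2-\|R_1v\|^2\big)+\E\,\cN(R_1v)\ge\tfrac1\ell\,\cE_A(v)+\cN(Pv).$$
Iterating this inequality gives (3).
\end{proof}

\section{The representation is noisy}
This section contains the thickening step. It does not involve coverings.

\begin{thm}\label{thicken}
Let $\pi$ be an $A$-noisy representation of $G$. Every harmonic cocycle $\beta$ of $\pi$ that vanishes on $[A,A]$ is zero.
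\end{thm}
\begin{proof}
We may assume that the values of $\beta$ span a dense subspace. For $k\in[A,A]$ we have $k\beta(g)=\beta(kg)=\beta(g\cdot g^{-1}kg)=\beta(g)$. So $\pi(A)$ is commutative. The two ways around a rectangle in $A$ give
\begin{equation}\label{rectangle}
(1-\pi(a'))\beta(a)=(1-\pi(a))\beta(a')\qquad(a,a'\in A).
\end{equation}
Since $\beta$ is harmonic, $\beta(X_n)$ is a martingale and $\E\|\beta(X_n)\|^2=n\|\beta\|^2$. We will show that this is $o(n)$.

Put $S_n=W_nW_n^*$ and $S_n'=W_n^*W_n$. These operators are $\cF$-measurable, and $0\le S_n\le S_{n-1}\le1$. The operator $W_n\pi(X_n)^{-1}$ is an average of elements of $\pi(A)$, so it is normal. It follows that
\begin{equation}\label{conj}
S_n\,\pi(X_n)=\pi(X_n)\,S_n',
\end{equation}
and the same holds with $X_n'$ in place of $X_n$.

\emph{Step 1: $\E\|S_n\beta(X_n)\|^2=o(n)$.} Let $e_n=\E\langle S_n\beta(X_n),\beta(X_n)\rangle$. Replace $S_n$ by $S_{n-1}$, and expand $\beta(X_n)=\beta(X_{n-1})+X_{n-1}\beta(s_n)$. The cross term has mean zero by harmonicity. Using \eqref{conj}, we obtain
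$$e_n\le e_{n-1}+\E\|W_{n-1}\beta(s_n)\|^2 .$$
The last term tends to $0$ by dominated convergence, because $\pi$ is $A$-noisy and $s_n$ is independent of $W_{n-1}$. So $e_n=o(n)$, and we conclude since $S_n^2\le S_n$.

\emph{Step 2: $\E\|(1-S_n)\beta(X_n)\|^2=o(n)$.} The vectors $\gamma_j=\E[\beta(s_j)|\cF]$ are identically distributed and centred, and $\gamma_j$ is independent of the earlier steps. Hence the vector
$$p_n:=\E[\beta(X_n)|\cF]=\sum_{j\le n}W_{j-1}\gamma_j$$
satisfies $\E\|p_n\|^2=\sum_{j\le n}\E\|W_{j-1}\gamma_j\|^2=o(n)$. The measures $\mu_0,\dots,\mu_{\ell-1}$ are symmetric, so $p_n^-:=\E[\beta(X_n^{-1})|\cF]$ has the same law as $p_n$. Therefore
$$q_n:=\E[\beta(X_n^{-1}X_n')|\cF]=p_n^-+W_n^*p_n$$
also satisfies $\E\|q_n\|^2=o(n)$.

Average \eqref{rectangle} over $a'$, with respect to the conditional law of $X_n^{-1}X_n'$ given $\cF$. This gives $(1-S_n')\beta(a)=(1-\pi(a))q_n$ for all $a\in A$. Now take $a=X_n'^{-1}X_n$. Since $\beta(X_n)-\beta(X_n')=X_n'\beta(a)$, equation \eqref{conj} yields
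$$\big\|(1-S_n)\big(\beta(X_n)-\beta(X_n')\big)\big\|\le2\|q_n\| .$$
Averaging over $X_n'$, we get $\|(1-S_n)\beta(X_n)\|\le\|p_n\|+2\|q_n\|$, which proves Step 2.

The two steps give $n\|\beta\|^2=o(n)$, so $\beta=0$.
\end{proof}

\section{The layer is essential}
Throughout this section $\bc:G\to H$ is a covering, with $H$ arbitrary.

\begin{defn}
A term $A$ of the derived series of $G$ is \emph{essential for $\bc$} if the following holds. For every representation $\rho$ of $H$ and every cocycle $b$ of $\rho$, the pull-back $\bc^*b$ is orthogonal to all harmonic cocycles of $\bc^*\rho$ that vanish on $A$.
\end{defn}

The group $G$ itself is always essential. Our goal is the following estimate, which is uniform in the representation.

\begin{thm}\label{slice}
Suppose that the layer $A$ is essential for $\bc$. For every $\delta>0$ there are $\varepsilon>0$ and $t_0$ with the following property. If $\rho$ is a representation of $H$ without nonzero invariant vectors, and $V\in\bc^*\rho$ satisfies $\|V\|\le1$ and $\cN(V)\le\varepsilon$, then
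$$\|\tau P^tV\|\le\delta\qquad\text{for all }t\ge t_0 .$$
\end{thm}

\subsection{Preliminary lemmas}
The letter $C$ denotes constants that depend only on $\bc$, on the measures $\mu_i$ and on the generating sets. For $\xi\in\rho$, put $\cE_H(\xi)=\sum_h\|h\xi-\xi\|^2$, where $h$ runs over the generators of $H$. Since $\mu$ has full support, Lemma \ref{transfer}(1) gives
\begin{equation}\label{tauenergy}
\cE_H(\tau F)\le C\,\cE(F).
\end{equation}
We also use the energy $\cE$ for scalar functions on $\Omega$.

\begin{lem}\label{leibniz}
Let $\xi\in\rho$, $f\in L^2(\Omega)$ and $F\in\bc^*\rho$, and put $\theta(x)=\langle F(x),\xi\rangle$. Then
\begin{align*}
\cE(f\,\iota\xi)&\le C\big(\cE(f)\|\xi\|^2+\|f\|^2\cE_H(\xi)\big),\\
\cE(\theta)&\le C\big(\cE(F)\|\xi\|^2+\|F\|^2\cE_H(\xi)\big).
\end{align*}
\end{lem}
\begin{proof}
We have $|c(g,x)|\le C|g|$. So the function $g\iota\xi-\iota\xi$ is bounded pointwise by $C|g|\,\cE_H(\xi)^{1/2}$. Now apply the product rule and use the second moment of $\mu$.
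\end{proof}

\begin{lem}\label{uniform}
Suppose that $A$ is essential for $\bc$. For every $\eta>0$ there is $K$ such that, for all $\rho$, all $\xi\in\rho$ and all $F\in\bc^*\rho$,
$$|\cE(F,\iota\xi)|^2\le\cE_H(\xi)\big(\eta\,\cE(F)+K\cE_A(F)+K\|\Delta F\|^2\big).$$
\end{lem}
\begin{proof}
Suppose that, for some $\eta$, the inequality with $K=n$ fails for $\rho_n,\xi_n,F_n$. We may normalize so that $\cE_H(\xi_n)=\cE(F_n)=1$. The left side is then at most $C$, by Lemma \ref{leibniz}. Hence $\cE_A(F_n)\to0$ and $\|\Delta F_n\|\to0$, while $|\cE(F_n,\iota\xi_n)|^2>\eta$.

Take ultraproducts along a non-principal ultrafilter. The sequence $(d\xi_n)$ defines a cocycle $b$ of $H$. Let $\rho$ be the separable subrepresentation spanned by its values. The sequence $(dF_n)$ defines a cocycle $\tilde\beta$ in the ultraproduct of the $\bc^*\rho_n$. Since $\|dF_n(g)\|\le C|g|$, ultralimits commute with sums against $\mu$. So $\tilde\beta$ is harmonic. It vanishes on $A$, because $\cE_A(F_n)\to0$ and $\mu_i$ has support $A$.

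The rule $1_E\cdot(v_n)\mapsto(1_Ev_n)$, for $E\subset\Omega$ measurable and $(v_n)\in\rho$, extends to an isometric embedding of $\bc^*\rho$ in this ultraproduct. Each $c(g,\cdot)$ has finite range, so the embedding is equivariant and sends $\bc^*b$ to $(d\,\iota\xi_n)$. Let $\beta$ be the orthogonal projection of $\tilde\beta$ to $\bc^*\rho$. It is a harmonic cocycle that vanishes on $A$, and
$$\langle\beta,\bc^*b\rangle=2\lim\cE(F_n,\iota\xi_n)\ne0 .$$
This contradicts the hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{slice}}
Put $F_j=P^jV$ and $\xi_j=\tau F_j$, so that $\|\xi_j\|\le C$. The spectrum of $\Delta$ lies in $[0,1]$, and the spectral theorem gives
\begin{equation}\label{spectral}
\sum_j\cE(F_j)\le1,\qquad\sum_jj\,\|\Delta F_j\|^2\le1,\qquad\sum_jj^2\,\cE(\Delta F_j)\le2 .
\end{equation}
The sequence $\cE(F_j)$ is non-increasing. So \eqref{tauenergy} gives $\cE_H(\xi_j)\le C\,\cE(F_j)\le C/j$ for $j\ge1$.

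The $F_j$ converge to an invariant vector. Its transfer is invariant by \eqref{tauenergy}, hence zero. Thus $\xi_j\to0$. Put $\theta_j(x)=\langle\Delta F_j(x),\xi_j\rangle$. Then
$$\|\xi_j\|^2-\|\xi_{j+1}\|^2\le2\operatorname{Re}\langle\xi_j-\xi_{j+1},\xi_j\rangle=2\operatorname{Re}\int w\,\theta_j\,dm .$$
Summing over $j$, we obtain the slicing inequality
\begin{equation}\label{slicing}
\|\tau P^tV\|^2\le2\sum_{j\ge t}\Big|\int w\,\theta_j\,dm\Big| .
\end{equation}

Let $\phi=w-1$ and $\Psi_j=\sum_{k<j}P^k\phi$. Then $w=1+P^j\phi+\Delta\Psi_j$, and we estimate the three resulting sums for $t\ge1$. The last two account for the fact that a quasi-isometry need not be a bijection.

\emph{The constant term.} We have $\int\theta_j\,dm=\cE(F_j,\iota\xi_j)$. Fix $\eta>0$ and take $K$ from Lemma \ref{uniform}. By the Cauchy--Schwarz inequality, \eqref{spectral} and Lemma \ref{noise}(3),
$$\sum_{j\ge t}\Big|\int\theta_j\,dm\Big|\le C\Big(\eta+K\ell\,\cN(V)+\frac Kt\Big)^{1/2}.$$

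\emph{The term $P^j\phi$.} We have $\int(P^j\phi)\,\theta_j\,dm=\cE\big(F_j,(P^j\phi)\,\iota\xi_j\big)$. By Lemma \ref{leibniz}, its modulus is at most
$$C\,\cE(F_j)^{1/2}\Big(\cE(P^j\phi)^{1/2}+\|P^j\phi\|\,\cE(F_j)^{1/2}\Big).$$
Since $\sum_{j\ge t}\cE(P^j\phi)\le\|P^t\phi\|^2$, the sum over $j\ge t$ is at most $C\|P^t\phi\|$. This tends to $0$ as $t\to\infty$, because $\E[\phi|\mathcal I]=0$.

\emph{The term $\Delta\Psi_j$.} We have $\int(\Delta\Psi_j)\,\theta_j\,dm=\cE(\theta_j,\Psi_j)$. Lemma \ref{leibniz} gives
$$\cE(\theta_j)\le C\big(\cE(\Delta F_j)+\|\Delta F_j\|^2/j\big),$$
so $\sum_jj^2\cE(\theta_j)\le C$ by \eqref{spectral}. The sum over $j\ge t$ is therefore at most
$$C\Big(\sum_{j\ge t}j^{-2}\,\cE(\Psi_j)\Big)^{1/2}.$$
Let $\sigma$ be the spectral measure of $\phi$ for $\Delta$. Then $\cE(\Psi_j)\le\int\min(j^2\lambda,1/\lambda)\,d\sigma(\lambda)$. The sum $\sum_{j\ge1}\min(\lambda,j^{-2}\lambda^{-1})$ is bounded for $\lambda\in[0,1]$. So the series $\sum_jj^{-2}\cE(\Psi_j)$ converges, and its tails tend to $0$.

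The last two bounds depend neither on $\rho$ nor on $V$. To conclude from \eqref{slicing}, choose first $\eta$, and then $\varepsilon$ and $t_0$. \qed

\section{The target is solvable}
The goal of this section is the following theorem. Together with Theorem \ref{thicken}, it gives the induction step.

\begin{thm}\label{target}
Let $\bc:G\to H$ be a covering with $H$ solvable, and suppose that the layer $A$ is essential for $\bc$. Then $\bc^*\rho$ is $A$-noisy for every weakly mixing representation $\rho$ of $H$.
\end{thm}

\subsection{Preliminary results on finite bundles}
We keep the hypotheses of Theorem \ref{target}. If $\rho$ is a bundle over $Z$, the vectors of $\bc^*\rho$ are sections over $\Omega\times Z$, and $G$ acts on this space by $g(x,z)=(gx,c(g,x)z)$.

\begin{lem}\label{quiet}
Let $\rho$ be a finite bundle such that $\bc^*\rho$ is not $A$-noisy. There is $\alpha>0$ such that, for every $\varepsilon>0$, some $u\in\bc^*\rho$ satisfies
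$$|u|\le1\ \text{ on }\Omega\times Z,\qquad\|u\|^2\ge\alpha,\qquad\cN(u)\le\varepsilon .$$
\end{lem}
\begin{proof}
Bounded sections are dense, so there is $v$ with $|v|\le1$ and $2\alpha:=\cS(v)>0$. Since $\nu$ is invariant, $|W_nv|\le1$. As $\E\|W_nv\|^2\ge2\alpha$, we have $\|W_nv\|^2\ge\alpha$ with probability at least $\alpha$. By Lemma \ref{noise}(1), a suitable realization of $W_nv$ works when $n$ is large.
\end{proof}

\begin{prop}\label{isometric}
Let $H$ act by isometries on a complete separable metric space $\Lambda$, preserving a probability measure $\nu$. Let $\rho$ be a weakly mixing bundle of constant finite rank $d$ over $(\Lambda,\nu)$. Then $\bc^*\rho$ is $A$-noisy.
\end{prop}
\begin{proof}
Identify the fibres with $\C^d$, and assume that $\nu$ has full support. For $r>0$, put
\begin{gather*}
p(z,y)=\frac{1_{B(z,r)}(y)}{\nu(B(z,r))},\qquad q(y)=\int p(z,y)\,d\nu(z),\\
k_r(z,z')=\int\frac{p(z,y)\,p(z',y)}{q(y)}\,d\nu(y).
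\end{gather*}
The measure $\kappa_r=k_r\cdot(\nu\otimes\nu)$ is invariant and has both marginals equal to $\nu$. It is carried by pairs of points at distance less than $2r$. Approximating by Lipschitz functions, we get
\begin{equation}\label{diagonal}
\lim_{r\to0}\int|f(z)-f(z')|^2\,d\kappa_r=0\qquad\text{for all }f\in L^2(\nu;\C^d).
\end{equation}

Let $\rho_r$ be the representation of $H$ on $L^2(\kappa_r;M_d(\C))$ given by
$$(hT)(hz,hz')=U(h,z)\,T(z,z')\,U(h,z')^* .$$
Multiplication by $\sqrt{k_r}$ embeds $\rho_r$ in $\rho\otimes\bar\rho$. So $\rho_r$ has no nonzero invariant vector.

Suppose that $\bc^*\rho$ is not $A$-noisy, and take $\alpha$ from Lemma \ref{quiet}. Apply Theorem \ref{slice} with $\delta=\alpha/(3\sqrt d)$ to get $\varepsilon$ and $t_0$. Choose $u$ as in Lemma \ref{quiet} with $\cN(u)\le\varepsilon/4$, and define $V_r\in\bc^*\rho_r$ by
$$V_r(x,z,z')=u(x,z)\,u(x,z')^* .$$
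The map $u\mapsto V_r$ is equivariant, and it is $2$-Lipschitz on sections bounded by $1$. So $\|V_r\|\le1$ and $\cN(V_r)\le\varepsilon$. The constant function $\mathrm{Id}\in\rho_r$ has norm $\sqrt d$. Theorem \ref{slice} therefore gives
$$|\langle\tau P^tV_r,\mathrm{Id}\rangle|\le\alpha/3\qquad(t\ge t_0,\ r>0).$$

On the other hand, put $\theta(x)=\int|u(x,z)|^2d\nu(z)$. By \eqref{diagonal} and dominated convergence, for fixed $t$ we have
\begin{align*}
\langle\tau P^tV_r,\mathrm{Id}\rangle&=\E\iint w(x)\,\big\langle X_tu(x,z),X_tu(x,z')\big\rangle\,d\kappa_r\,dm\\
&\underset{r\to0}{\longrightarrow}\ \int w\,P^t\theta\,dm .
\end{align*}
As $t\to\infty$, the right side tends to $\int w\,\E[\theta|\mathcal I]\,dm=\|u\|^2\ge\alpha$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{target}}
We argue by induction on the derived length of $\rho(H)$. If $\rho(H)$ is trivial, weak mixing forces the Hilbert space to be zero. Otherwise, let $B$ be the last nontrivial term of the derived series of $\rho(H)$. By induction, the conclusion holds for all weakly mixing representations that factor through $\rho(H)/B$.

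The group $B$ is countable, abelian and normal. So its spectral decomposition presents $\rho$ as a bundle over the dual group $Z=\widehat B$. The group $B$ acts trivially on $Z$ and by scalars on the fibres, and it generates the algebra $L^\infty(Z)$. Direct sums of $A$-noisy representations are $A$-noisy. By Lemma \ref{bundle}, it is thus enough to treat two cases.

\emph{Case 1: the relative square of $\rho$ is weakly mixing.} The relative square factors through $\rho(H)/B$, so its pull-back is $A$-noisy. For a unit vector $v\in\bc^*\rho$, define $\tilde v=vv^*/|v|$ pointwise on $\Omega\times Z$, with $\tilde v=0$ where $v=0$. This is a unit vector in the pull-back of the relative square, and the map $v\mapsto\tilde v$ is equivariant. By the Cauchy--Schwarz inequality, $|\langle v,v'\rangle|^2\le\langle\tilde v,\tilde v'\rangle$ for unit vectors $v,v'$. Applying this to $X_nv$ and $X_n'v$ gives $\cS(v)^2\le\cS(\tilde v)=0$.

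\emph{Case 2: $\rho$ is a finite bundle of rank $d$ over $(Z,\nu)$.} Write $L^2(Z,\nu)$ as the sum of a weakly mixing representation and of invariant subspaces of finite dimensions $d_1,d_2,\dots$. Orthonormal bases of these subspaces define an equivariant map from $Z$ to $\Lambda=\prod_n\C^{d_n}$, where $H$ acts unitarily on each factor. This action is isometric for the metric $\sum_n2^{-n}\min(1,|y_n-y_n'|)$. Equip $\Lambda$ with the image of $\nu$.

The representation $L^2(Z)\ominus L^2(\Lambda)$ is weakly mixing and factors through $\rho(H)/B$. So its pull-back is $A$-noisy. Denoting by $\E_\Lambda$ the conditional expectation onto $\Omega\times\Lambda$, we deduce that
\begin{equation}\label{kronecker}
\|f-\E_\Lambda f\|^2\le\cN(f)\qquad\text{for all }f\in L^2(\Omega\times Z).
\end{equation}

Now disintegrate $\nu$ over $\Lambda$ and regard $\rho$ as a bundle over $\Lambda$. Apply Lemma \ref{bundle} again. The finite summands are covered by Proposition \ref{isometric}. Let $\rho_0$ be the remaining summand, whose relative square $\rho_0^{(2)}$ over $\Lambda$ is weakly mixing. The projection onto $\rho_0$ commutes with $B$, hence with $L^\infty(Z)$. So $\rho_0$ is also a finite bundle over $Z$, of rank at most $d$.

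Suppose that $\bc^*\rho_0$ is not $A$-noisy. Take $\alpha$ and $u$ from Lemma \ref{quiet}, with $\cN(u)\le\alpha^2/(8d)$. Let $X_n$ and $\tilde X_n$ be two fully independent walks, and consider the pointwise inner product
$$f_n(x,z)=\big\langle X_nu(x,z),\,\tilde X_nu(x,z)\big\rangle .$$
The matrix $M(x,z)=\E\big[(X_nu)(X_nu)^*\big](x,z)$ is positive and has size at most $d$. Therefore
$$\E\|f_n\|^2=\int\operatorname{tr}(M^2)\ge\frac1d\int(\operatorname{tr}M)^2\ge\frac{\|u\|^4}d\ge\frac{\alpha^2}d .$$
The pointwise inner product is equivariant, and both of its arguments are bounded by $1$. Hence $\cN(f_n)\le2\cN(X_nu)+2\cN(\tilde X_nu)$. By Lemma \ref{noise}(2), $\E\,\cN(f_n)\le\alpha^2/(2d)$. Then \eqref{kronecker} gives
$$\E\|\E_\Lambda f_n\|^2\ge\frac{\alpha^2}{2d}\qquad\text{for all }n .$$

Let $\Theta\in\bc^*\rho_0^{(2)}$ be the section $uu^*$, computed in the fibres over $\Omega\times\Lambda$. Then $\|\E_\Lambda f_n\|^2=\langle X_n\Theta,\tilde X_n\Theta\rangle$, and the mean of this quantity is $\|P^n\Theta\|^2$. So $P^n\Theta$ converges to a nonzero invariant vector of $\bc^*\rho_0^{(2)}$. This contradicts Lemma \ref{transfer}(3). \qed

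\subsection{Proof of Theorems \ref{general} and \ref{main}}
\begin{proof}[Proof of Theorem \ref{general}]
Suppose that no $\Gamma_i$ is virtually indicable. Put $G=G_0$, and let $\bc_i:G\to G_i$ be the composite covering, $\bc_0$ being the identity. We show by induction on $i$ that $G^{(i)}$ is essential for $\bc_i$. This is trivial for $i=0$.

Assume it for some $i<\ell$, and put $A=G^{(i)}$. Let $\mathbf d:G_i\to\Gamma_{i+1}$ and $\mathbf e:\Gamma_{i+1}\to G_{i+1}$ be the given coverings. Let $b$ be a cocycle of a representation $\rho$ of $G_{i+1}$. Let $\beta$ be a harmonic cocycle of $\bc_{i+1}^*\rho$ that vanishes on $G^{(i+1)}=[A,A]$.

Write $\mathbf e^*\rho=\pi_1\oplus\pi_2$, where $\pi_1$ is weakly mixing and $\pi_2$ is a sum of finite-dimensional representations. Decompose $\mathbf e^*b=b_1+b_2$ and $\beta=\beta_1+\beta_2$ accordingly.

By Lemma \ref{transfer}(3), $\mathbf d^*\pi_1$ is a weakly mixing representation of the solvable group $G_i$. By Theorem \ref{target}, $\bc_i^*\mathbf d^*\pi_1$ is $A$-noisy. So $\beta_1=0$ by Theorem \ref{thicken}.

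By Lemma \ref{finite}(1), $b_2$ is an almost coboundary, and hence so is $\bc_i^*\mathbf d^*b_2$. It is therefore orthogonal to the harmonic cocycle $\beta_2$. We conclude that $\langle\bc_{i+1}^*b,\beta\rangle=0$, which completes the induction.

Thus the trivial subgroup is essential for $\bc_\ell$. In other words, every cocycle of $G_\ell$ pulls back to an almost coboundary. By Lemma \ref{transfer}(2), every cocycle of $G_\ell$ is an almost coboundary. This contradicts Lemma \ref{finite}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be quasi-isometric to $G$, and let $\ell$ be the derived length of $G$. The group $\Gamma$ is amenable, since amenability is a quasi-isometry invariant. Start from $G_\ell=G$ and apply Lemma \ref{exist} repeatedly, going backwards. This produces a chain of coverings as in Theorem \ref{general}, in which each $G_i$ is the product of $G$ with a finite cyclic group, and each $\Gamma_i$ is the product of $\Gamma$ with a finite cyclic group. The group $G_0$ still has derived length $\ell$. So some $\Gamma_i$ is virtually indicable, and then so is $\Gamma$.
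\end{proof}

\section{Further questions}
\begin{question}
Is every group quasi-isometric to an infinite finitely generated elementary amenable group virtually indicable?
\end{question}
Our proof uses abelian layers twice, in \eqref{rectangle} and in the spectral decomposition of Section 5. It does not treat arbitrary locally finite layers.

\begin{question}
Does Theorem \ref{main} hold with integrable measure equivalence in place of quasi-isometry?
\end{question}
Some integrability is necessary, since all infinite amenable groups are measure equivalent. We used the boundedness of $c$ in Lemmas \ref{transfer}, \ref{leibniz} and \ref{uniform}.

\begin{question}
Is every group quasi-isometric to a finitely generated solvable group elementary amenable?
\end{question}
Theorem \ref{main} provides a first homomorphism onto $\Z$. We obtain no information on its kernel, which need not be finitely generated.

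\end{document}
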